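\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Elementary pyjama}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E(\eps)$ be the ``pyjama stripe'' of complex numbers with real part at distance less than $\eps$ from an integer. Manners proved that finitely many rotations of $E(\eps)$ cover the plane. Kravitz and Leng bounded the number of rotations by $\exp\exp\exp(\eps^{-O(1)})$, and Li lowered this to $\exp((\log \eps^{-1})^{50000})$. All three proofs go through $\times2,\times3$-type dynamics on a solenoid. We give a two-page proof of the stronger bound $\exp(O((\log\eps^{-1})^2))$, based on Chebyshev's Inequality, the Chinese Remainder Theorem, and the pigeonhole principle. An optional further argument improves the bound to $\eps^{-O(1)}$.
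\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a covering question of Iosevich, Kolountzakis, and Matolcsi~\cite{IKM}. Write $\|x\|$ for the distance from $x\in\R$ to $\Z$, and let
$$E(\eps):=\{z\in\C:\|\Re(z)\|<\eps\}$$
be the ``pyjama stripe''. Their Pyjama Problem is to decide whether finitely many rotations of $E(\eps)$ about the origin can cover $\C$, no matter how small $\eps>0$ is.

Malikiosis, Matolcsi, and Ruzsa~\cite{MMR} ruled out periodic coverings for $\eps<1/3$ and proved that coverings exist for $\eps>1/5$. Manners~\cite{Man} then handled every $\eps>0$, without bounds, by proving a version of Furstenberg's $\times2,\times3$ Theorem on a solenoid. Green~\cite[Problem 41]{Green} asked how many rotations are needed. Kravitz and Leng~\cite{KL} showed that $\exp\exp\exp(\eps^{-C})$ suffice for all $0<\eps<1/10$. They made Manners's argument effective with the help of Baker's Theorem and the entropy method of Bourgain, Lindenstrauss, Michel, and Venkatesh~\cite{BLMV}. Recently Li~\cite{Li} reached $\exp((\log\eps^{-1})^{50000})$ for small $\eps$ by running the same scheme with a growing number of primes and using a zero-free half-plane for Hecke $L$-functions.

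Our purpose is to give a short elementary proof of the theorem of Kravitz and Leng. The proof yields the following stronger bound.

\begin{theorem}\label{thm:main}
For some absolute constant $C>0$ and all $0<\eps<1/10$, the plane is a union of at most $\exp(C(\log\eps^{-1})^2)$ rotations of $E(\eps)$.
\end{theorem}

Apart from the basic arithmetic of $\Z[i]$, the only result that we quote in this proof is Bertrand's postulate for primes congruent to $1$ modulo $4$. Even this is unnecessary for the bound of~\cite{KL} (see Section~\ref{sec:remarks}).

With random sampling and Weil's bound for exponential sums, the same method attains the polynomial bound that Green proposed as a target.

\begin{theorem}\label{thm:poly}
For some absolute constant $C>0$ and all $0<\eps<1/10$, the plane is a union of at most $\eps^{-C}$ rotations of $E(\eps)$.
\end{theorem}

\subsection{Main counting result}

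A \emph{rotation} is a complex number of modulus $1$, and it is \emph{rational} if it lies in $\Q(i)$. For a set $\Theta$ of rotations, let
$$U(\Theta,\eps):=\{z\in\C:\|\Re(\theta z)\|\geq\eps\text{ for all }\theta\in\Theta\}$$
be the set left uncovered by the stripes $\theta^{-1}E(\eps)$. Rational rotations cannot make this set empty~\cite{MMR}. We will show that they can make it, and even its sumset, very sparse.

\begin{theorem}[Sparsity lemma]\label{thm:sparse}
Let $0<\eps<1/10$. There are a set $\Theta$ of $\eps^{-O(1)}$ rational rotations, an integer $Q$, and a Gaussian integer $D$, with
$$\eps^{-2}\leq Q\leq\exp(O((\log\eps^{-1})^2))\quad\text{and}\quad Q^{20}\leq|D|\leq Q^{21},$$
such that $U(\Theta,\eps)+U(\Theta,\eps)$ is covered, modulo $D\Z[i]$, by $Q$ discs of radius $1/2$.
\end{theorem}

Here and throughout, implied constants are absolute.

\subsection{Organization}
Section~\ref{sec:strategy} explains the strategy and the origins of its ingredients. Sections~\ref{sec:sparse} and~\ref{sec:deduction} contain the entire proof of Theorem~\ref{thm:main}. Section~\ref{sec:poly}, which can be skipped, proves Theorem~\ref{thm:poly}. Section~\ref{sec:remarks} contains two remarks.

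\section{General strategy}\label{sec:strategy}

\subsection{Sums of two rotations}
The proofs in~\cite{Man,KL,Li} follow the orbit of a point under rational rotations and bring in irrational rotations only at the end. Much of their work goes into showing that the difference set of the orbit is dense unless the point is nearly rational.

We instead follow a plan suggested by Malikiosis, Matolcsi, and Ruzsa. Every $t\in[0,1]$ is a sum of two rotations. Hence, by adding rotations to $\Theta$, we can force any chosen multiples $tz$ of an uncovered point $z$ to lie in $U+U=U-U$, where $U=U(\Theta,\eps)$. Combining this idea with compactness, they proved that a finite covering by slightly wider stripes exists whenever $U-U$ is not dense in the associated torus~\cite[Theorem 4.3]{MMR}. In their closing remark they raised the possibility that sufficiently many rational rotations always achieve this. Theorem~\ref{thm:sparse} confirms that they do, and Section~\ref{sec:deduction} is a finitary substitute for their compactness argument.

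\subsection{Counting digits}
To prove Theorem~\ref{thm:sparse}, we take a Gaussian prime $P$ of norm $p=\eps^{-O(1)}$ and multiply the period lattice by $P$ repeatedly. At each step a point acquires one more ``base-$P$ digit'', with $p$ possible values. A second-moment estimate shows that $p$ new rotations exclude all but $O(\eps^{-2})$ of these values. So the uncovered area grows much more slowly than the area of the torus.

Fixing the earlier digits and taking a second moment over multipliers is the mechanism behind the arguments of Host~\cite{Host} and of~\cite{BLMV}, and Theorem~\ref{thm:sparse} takes the place of the entropy step in~\cite{KL}. Because our prime is large in terms of $\eps$, one digit at a time is enough, and counting replaces entropy. Li~\cite{Li} also covers residue classes by short products of rotations. His factors come from small primes, which is why $L$-functions appear. We choose the factors by the Chinese Remainder Theorem.

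\section{Proof of the sparsity lemma}\label{sec:sparse}

Set $K:=\lceil16\eps^{-2}\rceil$. For every $x\geq7$ there is a prime congruent to $1$ modulo $4$ in $[x,2x]$ (see~\cite{Breusch}). Fix such a prime $p$ with $K^{120}\leq p\leq2K^{120}$. Then $p=P\overline P$ for coprime Gaussian primes $P,\overline P$, and $0,1,\ldots,p-1$ represent the elements of the field $\Z[i]/P\Z[i]\cong\F_p$.

\subsection{Two elementary lemmas}
The first lemma is a standard second-moment argument about dilates, in the style of Alon and Peres~\cite{AP}.

\begin{lemma}\label{lem:moment}
For any real numbers $(\gamma_c)_{c\in\F_p}$, the set
$$A:=\{x\in\F_p:\|\gamma_c+cx/p\|\geq\eps/2\text{ for all }c\in\F_p\}$$
has at most $K$ elements.
\end{lemma}

\begin{proof}
Assume that $A\neq\emptyset$, and set $s:=\lfloor\eps p/2\rfloor\geq\eps p/4$. For uniformly random $(c,h)\in\F_p^2$, let $Y$ count the $x\in A$ with $cx+h\in\{1,\ldots,s\}$. The variables $cx+h$ are uniform and pairwise independent, so $\operatorname{Var}Y\leq\mathbb EY=|A|s/p$. Chebyshev's Inequality gives $\mathbb P(Y=0)\leq p/(s|A|)$.

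On the other hand, let $a_c$ be an integer nearest to $p\gamma_c$, and suppose that $h\in a_c+\{1,\ldots,s\}$. If $cx+h\in\{1,\ldots,s\}$, then $\|(a_c+cx)/p\|\leq(s-1)/p$, so $\|\gamma_c+cx/p\|<\eps/2$ and $x\notin A$. Thus $\mathbb P(Y=0)\geq s/p$. Comparing the two bounds gives $|A|\leq(p/s)^2\leq K$.
\end{proof}

The second lemma supplies one rotation for each slope $c$.

\begin{lemma}\label{lem:residues}
There are a set $B$ of $p$ rational rotations and a nonzero $D_0\in\Z[i]$, with $\log|D_0|=O((\log p)^2)$, such that the numbers $D_0b$ for $b\in B$ are Gaussian integers and are distinct modulo $P$.
\end{lemma}

\begin{proof}
Let $g$ be a primitive root modulo $p$, and set $L:=\lceil\log_2p\rceil$. By the Chinese Remainder Theorem, there are $w_0,\ldots,w_L\in\Z[i]$, all congruent to $1$ modulo $\overline P$, with
$$w_j\equiv g^{2^j}\pmod P\quad(0\leq j<L),\qquad w_L\equiv0\pmod P.$$
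After reducing modulo $p$, we may assume that $|w_j|\leq p$. Note that $\overline{w_j}\equiv1\pmod P$. Set $D_0:=\prod_j\overline{w_j}$, so that $1\leq|D_0|\leq p^{L+1}$. For $S\subseteq\{0,\ldots,L\}$, the rotation $b_S:=\prod_{j\in S}w_j/\overline{w_j}$ satisfies
$$D_0b_S=\prod_{j\in S}w_j\prod_{j\notin S}\overline{w_j}\equiv\prod_{j\in S}w_j\pmod P.$$
These products include $0$ and, by binary expansion, every power of $g$. Let $B$ contain one $b_S$ for each residue class.
\end{proof}

\subsection{The main argument}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
For $n\geq0$, define
$$\Theta_n:=\{b(\overline P/P)^j:b\in B,\ 1\leq j\leq n\},\qquad D_n:=D_0P^n,\qquad W_n:=U(\Theta_n,\eps/2).$$
Since $D_n\Theta_n\subseteq\Z[i]$, the set $W_n$ is $D_n\Z[i]$-periodic. Let $\mu_n$ be its area in the torus $\C/D_n\Z[i]$. We claim that
\begin{equation}\label{eq:area}
\mu_n\leq|D_0|^2K^n.
\end{equation}
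This is an equality for $n=0$, since $W_0=\C$. For $n\geq1$, we have
$$\mu_n=\int_{\C/D_{n-1}\Z[i]}\#\{x\in\{0,\ldots,p-1\}:z+xD_{n-1}\in W_n\}\,dz.$$
The integrand vanishes unless $z\in W_{n-1}$, so it is enough to bound it by $K$. For $b\in B$ and $\theta:=b(\overline P/P)^n$, we have
$$\Re(\theta(z+xD_{n-1}))=\Re(\theta z)+c_bx/p,\quad\text{where }c_b:=\Re(D_0b\overline P^{\,n+1})\in\Z.$$
From $2\Re(w)=w+\overline w$ we get $2c_b\equiv D_0b\overline P^{\,n+1}\pmod P$. By Lemma~\ref{lem:residues}, the $p$ integers $c_b$ are therefore distinct modulo $p$. Lemma~\ref{lem:moment} now bounds the integrand by $K$, and \eqref{eq:area} follows.

Take the least $n$ with $K^n\geq|D_0|^4K^2$, and set $\Theta:=\Theta_n$, $D:=D_n$, and $Q:=K^{3n}$. Then $Q\geq\eps^{-2}$ and $\log Q=O((\log p)^2)=O((\log\eps^{-1})^2)$. Also $|\Theta|\leq pn=\eps^{-O(1)}$, and $|D|=|D_0|p^{n/2}$ lies between $Q^{20}$ and $Q^{21}$.

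Choose a maximal $\eps$-separated subset of $U:=U(\Theta,\eps)$ in $\C/D\Z[i]$, and let $M$ be its size. The open discs of radius $\eps/2$ around its points are disjoint and lie in $W_n$, so \eqref{eq:area} gives $M\leq|D_0|^2K^{n+1}$. By maximality, the discs of radius $\eps$ around these points cover $U$. Hence $U+U$ is covered by $M^2\leq Q$ discs of radius $2\eps<1/2$.
\end{proof}

\section{From the sparsity lemma to the main theorem}\label{sec:deduction}

Fix $\Theta,Q,D$ as in Theorem~\ref{thm:sparse}, and set $U:=U(\Theta,\eps)$ and $\Lambda:=D\Z[i]$. Let $V\supseteq U+U$ be the union of the $\Lambda$-translates of the $Q$ discs.

For $t\in[0,1]$, the rotation $u_t:=t/2+i\sqrt{1-t^2/4}$ satisfies $u_t+\overline{u_t}=t$. For $T\subseteq[0,1]$, define
$$\Theta[T]:=\{\theta u_t,\ \theta\overline{u_t}:\theta\in\Theta,\ t\in T\}.$$
If $z\in U(\Theta[T],\eps)$ and $t\in T$, then $u_tz$ and $\overline{u_t}z$ both lie in $U$. Adding them shows that
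\begin{equation}\label{eq:multiples}
Tz\subseteq V\quad\text{for all }z\in U(\Theta[T],\eps).
\end{equation}

\subsection{Lattice point statement}
Call $\rho$ an \emph{$R$-approximant} of $w\in\C$ if $|w-\rho|\leq R$ and $q\rho\in\Lambda$ for some integer $1\leq q\leq R$. Since $\Lambda$ is very coarse, approximants respect division by small integers. (Manners~\cite{Man} uses a similar consistency of nearby lattice points.)

\begin{lemma}\label{lem:consistent}
Let $b$ be a positive integer with $(b+1)R^3<|D|$. If $\rho,\rho'$ are $R$-approximants of $w,w/b$, respectively, then $\rho=b\rho'$.
\end{lemma}

\begin{proof}
Take $q,q'\leq R$ with $q\rho,q'\rho'\in\Lambda$. Then $qq'(\rho-b\rho')$ lies in $\Lambda$ and has modulus at most $(b+1)R^3<|D|$, so it is zero.
\end{proof}

\begin{lemma}\label{lem:lattice}
Set $J:=Q^6$ and $T:=\{k/(Q\cdot j!):0\leq k\leq Q,\ 1\leq j\leq J\}$. If $Tz\subseteq V$, then $z=\rho+y$, where $|y|\leq Q$ and $\rho$ is a Gaussian integer divisible by every positive integer $b\leq Q^5$.
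\end{lemma}

\begin{proof}
Let $1\leq j\leq J$ and $w:=z/j!$. Two of the $Q+1$ points $kw/Q\in V$ lie in the same disc modulo $\Lambda$. Subtracting them gives $|qw/Q-\lambda|\leq1$ for some $1\leq q\leq Q$ and $\lambda\in\Lambda$. So $\rho_j:=Q\lambda/q$ is a $Q$-approximant of $z/j!$.

Since $(J+1)Q^3<|D|$, Lemma~\ref{lem:consistent} gives $\rho_{j-1}=j\rho_j$ for $2\leq j\leq J$. Thus $\rho:=\rho_1=J!\rho_J$ lies in $(J!/q)\Z[i]$ for some $q\leq Q$. If $b\leq Q^5$, then $bq\leq J$, so $b$ divides $J!/q$.
\end{proof}

\subsection{A few more rotations}
The points described by Lemma~\ref{lem:lattice} are easy to cover. For a positive integer $N$, consider the rotations
\begin{equation}\label{eq:vs}
v_s:=\frac{(N+is)^2}{N^2+s^2}=e^{2i\arctan(s/N)}\qquad(-N\leq s\leq N).
\end{equation}
The map $s\mapsto v_s$ is $(2/N)$-Lipschitz and traces a half-circle from $-i$ to $i$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
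Take $T$ from Lemma~\ref{lem:lattice} and $N:=Q^2$. Let $\Psi$ consist of $\Theta[T]$ together with the rotations $v_s$ for integers $|s|\leq N$. Then
$$|\Psi|=O(|\Theta|Q^7)=\exp(O((\log\eps^{-1})^2)).$$
Suppose that some $z$ lies in $U(\Psi,\eps)$. By \eqref{eq:multiples}, we can write $z=\rho+y$ as in Lemma~\ref{lem:lattice}. Since $N^2+s^2\leq Q^5$, each $v_s\rho$ is a Gaussian integer, so $\Re(v_sz)\equiv\Re(v_sy)\pmod1$. The sequence $\Re(v_sy)$ moves from $-\Re(iy)$ to $\Re(iy)$ in steps of size at most $2|y|/N\leq2/Q<\eps$. Some term therefore lies in $(-\eps,\eps)$, which contradicts $z\in U(\Psi,\eps)$.
\end{proof}

\section{Polynomial bounds}\label{sec:poly}

The proof of Theorem~\ref{thm:main} is now complete, and we turn to Theorem~\ref{thm:poly}. The set $\Theta$ already has polynomial size, so the task is to use fewer multipliers $t$ and fewer rotations $v_s$. We select both at random. Keep $\Theta,Q,D,\Lambda,V$ from Section~\ref{sec:deduction}, and set $R:=5Q$. Since $E(\eps)$ increases with $\eps$, we may assume that $\eps$ is sufficiently small.

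\subsection{Sampling the multipliers}

\begin{lemma}\label{lem:sample}
There is a set $T_0\subseteq[0,1]$ of size $O(\log Q)$ such that every $z$ with $T_0z\subseteq V$ has an $R$-approximant.
\end{lemma}

\begin{proof}
Set $m:=2Q$, and obtain $V'$ from $V$ by enlarging each disc to radius $1$. Call $w\in\frac12\Z[i]$ \emph{poor} if $kw/m\in V'$ for at most $Q$ values $k\in\{1,\ldots,m\}$. Let $T_0$ consist of $r$ independent uniform samples from $\{1/m,\ldots,m/m\}$. For poor $w$, the event $T_0w\subseteq V'$ has probability at most $2^{-r}$. This event depends only on the class of $w$ modulo $m\Lambda$, and there are $4m^2|D|^2$ classes. So for some $r=O(\log Q)$ we can fix $T_0$ such that none of these events occurs.

Now suppose that $T_0z\subseteq V$, and take $w\in\frac12\Z[i]$ with $|z-w|\leq1/2$. Then $T_0w\subseteq V'$, so $w$ is not poor, and two of the points $kw/m$ lie in the same enlarged disc modulo $\Lambda$. Hence $|qw/m-\lambda|\leq2$ for some $1\leq q\leq m$ and $\lambda\in\Lambda$, and $|z-m\lambda/q|\leq2m+1/2\leq R$.
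\end{proof}

\subsection{Sampling the rational rotations}
We can no longer afford to divide by all integers up to $Q$, so we must directly cover points near rationals whose denominators have only large prime factors. We use the following standard estimate. Let $\ell$ be prime, and let $f=g/h$ be a nonconstant rational function over $\F_\ell$ with $\deg g,\deg h\leq2$. Weil's bound (see~\cite{MM}) says that $\sum_{h(x)\neq0}e^{2\pi ikf(x)/\ell}=O(\sqrt\ell)$ whenever $\ell\nmid k$. By the Erd\H os--Tur\'an Inequality~\cite[Chapter 2]{KN}, every interval $I\subseteq\R/\Z$ then satisfies
\begin{equation}\label{eq:weil}
\#\{x\in\F_\ell:h(x)\neq0,\ f(x)/\ell\in I\}=|I|\ell+O(\sqrt\ell\log\ell).
\end{equation}

From now on, let $N$ in \eqref{eq:vs} be a power of $2$ with $R^3\leq N\leq2R^3$, and write $b_s:=N^2+s^2$. A \emph{type} is a triple $(q,\alpha,y)$, where
\begin{itemize}
\item $q\leq R$ is a positive integer all of whose prime factors exceed $\eps^{-3}$;
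\item $\alpha=\alpha_1+i\alpha_2\in\Z[i]/q\Z[i]$ satisfies $\gcd(\alpha_1,\alpha_2,q)=1$;
\item $y\in\C$ satisfies $|y|\leq R$.
\end{itemize}
An integer $s$ \emph{catches} this type if either $\gcd(b_s,q)>1$ or
$$\|f(s)/q+\Re(v_sy)\|<\eps/2,\quad\text{where }f(s):=\Re(\alpha(N+is)^2)\,b_s^{-1}\in\Z/q\Z.$$

\begin{lemma}\label{lem:catch}
Every type is caught by $\gg\eps N$ integers $s\in[-N,N]$.
\end{lemma}

\begin{proof}
First suppose that $q=1$; we may assume that $y\neq0$. The map $s\mapsto|\Re(v_sy)|$ is $(2|y|/N)$-Lipschitz from the real interval $[-N,N]$ onto $[0,|y|]$. The points of $[0,|y|]$ within $\eps/4$ of an integer have measure at least $\eps|y|/4$, so their preimage has measure at least $\eps N/8$. Rounding $s$ to the nearest integer changes the value by at most $R/N<\eps/4$. So at least $\eps N/8$ integers catch the type.

Now suppose that $q>1$. On a block of $q$ consecutive integers, $\Re(v_sy)$ varies by at most $2R^2/N<\eps/4$. It thus suffices to show, for each interval $I\subseteq\R/\Z$ of length $\eps/4$, that $\gg\eps q$ residues $s$ modulo $q$ satisfy $\gcd(b_s,q)>1$ or $f(s)/q\in I$. Fix a prime $\ell\mid q$. The formal derivative of $f$ is
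$$f'(s)=2N(\alpha_2s^2-2\alpha_1Ns-\alpha_2N^2)\,b_s^{-2},$$
and its numerator is a nonzero polynomial modulo $\ell$. Split the residues modulo $q$ into classes $s\equiv s_0\pmod{q/\ell}$, each of size $\ell$. If $\gcd(b_{s_0},q/\ell)>1$, then the whole class qualifies. Consider any other class.

If $\ell^2\nmid q$, then $s$ runs over all residues modulo $\ell$. By the Chinese Remainder Theorem, $f(s)/q\equiv\gamma+\kappa f(s)/\ell\pmod1$ whenever $\ell\nmid b_s$, with $\gamma$ and $\kappa\in\F_\ell^\times$ constant on the class. Since $\ell>\eps^{-3}$, the estimate \eqref{eq:weil} gives $\gg\eps\ell$ qualifying residues.

If $\ell^2\mid q$, then $f(s_0+hq/\ell)\equiv f(s_0)+hf'(s_0)q/\ell\pmod q$. We have $\ell\nmid f'(s_0)$ outside of a proportion at most $2/\ell$ of all classes. In that case the values $f(s)/q$ are $\ell$ equally spaced points, and $\gg\eps\ell$ of them lie in $I$. Summing over the classes proves the lemma.
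\end{proof}

\subsection{The main argument}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Fix an $(\eps/2)$-net of the disc $|y|\leq R$ with $O(R^2\eps^{-2})$ points. There are $R^{O(1)}$ types with $y$ in this net. By Lemma~\ref{lem:catch}, random sampling and a union bound give a set $S$ of $O(\eps^{-1}\log R)$ integers in $[-N,N]$ such that each of these types is caught by some $s\in S$. Set $J:=\lfloor\log_2R\rfloor+1$ and
$$\mathcal B:=\{b_s:s\in S\}\cup\{1,\ldots,\lfloor\eps^{-3}\rfloor\},\qquad T:=\{t/b^j:t\in T_0,\ b\in\mathcal B,\ 0\leq j\leq J\}.$$
The set $\Psi:=\Theta[T]\cup\{v_s:s\in S\}$ has size $\eps^{-O(1)}$. Suppose that some $z$ lies in $U(\Psi,\eps)$.

By \eqref{eq:multiples} and Lemma~\ref{lem:sample}, each $z/b^j$ with $b\in\mathcal B$ and $0\leq j\leq J$ has an $R$-approximant. Let $\rho$ be an $R$-approximant of $z$, and write $z=\rho+y$ and $\rho=\alpha/q$. Here $q\leq R$ is the \emph{denominator} of $\rho$, meaning the least positive integer with $q\rho\in\Z[i]$.

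Let $b\in\mathcal B$. Since $(b+1)R^3\leq9R^9<|D|$, repeated use of Lemma~\ref{lem:consistent} shows that $\rho/b^J$ is an $R$-approximant of $z/b^J$. Its denominator is therefore at most $R$. If a prime $\ell\mid b$ divided the denominator of $\rho/b$, then $\ell^J>R$ would divide that of $\rho/b^J$. So the denominator of $\rho/b$ is coprime to $b$, and hence equals $q$. In other words,
$$\gcd(b,q)=1\quad\text{and}\quad b\mid\alpha\qquad\text{for all }b\in\mathcal B.$$

In particular, all prime factors of $q$ exceed $\eps^{-3}$. Choose a net point $y'$ within $\eps/2$ of $y$, and choose $s\in S$ catching the type $(q,\alpha,y')$. As $\gcd(b_s,q)=1$, we have $\|f(s)/q+\Re(v_sy')\|<\eps/2$. As $b_s\mid\alpha$, we have $\Re(v_s\rho)\equiv f(s)/q\pmod1$. Hence $\|\Re(v_sz)\|<\eps$, a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{The choice of prime}
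Section~\ref{sec:deduction} does not use the upper bound on $|D|$. Consequently, Sections~\ref{sec:sparse} and~\ref{sec:deduction} produce a covering by $\exp(O((\log p)^2))$ rotations from \emph{any} prime $p\geq K^{120}$ with $p\equiv1\pmod4$. Following Euclid, one may take a prime factor of $((K^{120})!)^2+1$. This gives the bound $\exp(\eps^{-O(1)})$, and so the theorem of Kravitz and Leng, with no input on the distribution of primes.

\subsection{The exponent}
We have not tried to optimize the constant in Theorem~\ref{thm:poly}. In the other direction, Li~\cite{Li} showed that at least $(\pi/2+1/300)\eps^{-1}$ rotations are needed for small $\eps$. We do not know whether $\eps^{-1-o(1)}$ rotations suffice.

\end{document}
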